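\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ot}{\otimes}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}

\title[On the fibers of the Prym map]{On the fibers of the Prym map and the
relative irregularity of fibered surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The Prym variety $P(Y/X)$ of a covering $Y\to X$ of smooth complex
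projective curves is the identity component of the kernel of the norm map
$J(Y)\to J(X)$. The local Prym--Torelli problem asks when a covering can be
deformed without changing its Prym variety, that is, when the Prym map has
a fiber of positive dimension. For double coverings one has the following
result of Naranjo and Ortega \cite{NO}.

\medskip
\noindent{\bf Theorem.} {\em The Prym map for double coverings of curves of
positive genus, branched at $6$ or more points, is injective.}
\medskip

In higher degree the problem has been studied for special monodromy groups.
For cyclic coverings, Lange and Ortega \cite{LO} prove generic finiteness
in most cases, and Agostini \cite{Ag} determines the ramification of the
Prym map for \'etale coverings of curves of genus $2$. Albano and Pirola
\cite{AP} consider \'etale cyclic coverings of odd prime degree of
hyperelliptic curves. They find fibers of positive dimension in degree $3$
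for genus $2$, $3$ and $4$, and in degree $5$ for genus $2$.

Here we determine all the genera $g\ge 2$ and the degrees $d$ for which such
fibers exist. We make no assumption on the monodromy or on the ramification,
and the curves need not be general.

\medskip
\noindent{\bf Theorem 1.} {\em Let $g\ge 2$ and $d\ge 2$. There is a
non-isotrivial family of coverings of degree $d$ of curves of genus $g$ with
constant Prym variety iff
$$(g-1)(d-2)\le 3 .$$
For any such family, the degree $R$ of the ramification divisor satisfies
$$(d+1)R\le 4g(d-1)\bigl(3-(g-1)(d-2)\bigr).$$}
\medskip

In particular, for $d\ge 3$ every fiber of the Prym map is finite as soon as
$g(X)\ge 5$, or $g(X)\ge 2$ and $g(Y)\ge 11$. Both bounds are sharp.

The problem is closely related to that of bounding the relative irregularity
$q_f:=q(S)-g(B)$ of a non-isotrivial fibration $f\colon S\to B$ in curves of
genus $h$. Xiao's conjecture $q_f\le (h+1)/2$ was disproved by Pirola
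\cite{Pi}. His example, like those of \cite{AP}, comes from a fiber of a Prym
map. The modified conjecture of \cite{BGN} predicts $q_f\le h/2+1$, and it is
proved there when the general fiber has maximal Clifford index. We do not
prove this conjecture in general. Theorem 1 gives it, up to five numerical
types which we cannot exclude, for the fibrations obtained from Prym maps over
curves of genus at least $2$.

\medskip
\noindent{\bf Corollary 2.} {\em Let $f\colon S\to B$ be a non-isotrivial
fibration of genus $h$. Assume that, after a base change, the general fibers
form a family of coverings of degree $d\ge 2$ of curves of genus $g\ge 2$ with
constant Prym variety. Then $q_f\le h/2+1$, unless possibly $(g,d,h)$ is one of
$$(2,3,7),\quad (2,3,8),\quad (2,4,7),\quad (3,3,9),\quad (3,3,10).$$
If $h\ge 11$, then $q_f\le (h+1)/2$.}
\medskip

Finally we consider a single isogeny factor of the Jacobian. If $Z\to X$ is a
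Galois covering with group $G$, every rational representation $V$ of $G$
defines an abelian variety $P_V$ (cf. \S\ref{admissible}). Landesman, Litt and
Sawin \cite{LLS} prove a generic Torelli theorem in this setting when $g(X)$ is
large with respect to the dimension of the representation. For finiteness we
obtain bounds that are independent of $G$ and $V$.

\medskip
\noindent{\bf Theorem 3.} {\em Let $Z_t\to X_t$ be a family of $G$-coverings of
curves of genus $g$, and let $V\ne 0$ be a rational representation of $G$ on
which the local monodromy at each branch point acts non-trivially. Assume that
$P_V$ is constant and that one of the following holds:
\begin{itemize}
\item[a)] $g\ge 6$ and some $X_t$ satisfies the Gieseker--Petri condition;
\item[b)] $g\ge 5$ and $G$ has odd order.
\end{itemize}
Then the family is isotrivial.}
\medskip

Thus for $g\ge 6$ the period map of such a $P_V$ is generically finite on every
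component of the Hurwitz space. This fails for $g=5$, where \'etale double
coverings have $12$ moduli and their Prym varieties at most $10$.

The proofs compare the degree of the Hodge bundle of $P_V$ with the slope of
the family of base curves. Formulas for this degree are well known
(cf. \cite{BR}, \cite{Ch}). For Teichm\"uller curves, and so for coverings of
elliptic curves branched at one point, degree computations of this kind have
been used to bound constant factors by M\"oller \cite{Mo} and by Eskin,
Kontsevich and Zorich \cite{EKZ}. We combine the formula with the slope
inequality of Cornalba--Harris and Xiao, and we control the collisions of
branch points by a matrix inequality of Rotfel'd.
\medskip

\noindent{\bf Notation and conventions.}
The ground field is $\mathbb C$. A {\em covering} is a finite morphism of
smooth connected projective curves. A {\em family} of coverings is a finite
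morphism between smooth families of such curves over a smooth connected curve
$T$, not necessarily complete. It is {\em isotrivial} if two general members
are isomorphic as coverings. A family of polarized abelian varieties is
{\em constant} if its members are isomorphic. It is enough that they be
isogenous, since an isogeny class contains only countably many polarized
abelian varieties.

The coverings with given $g$, $d$ and $R$ are parametrized by finitely many
Hurwitz varieties. Hence the Prym map has an infinite fiber iff there is a
non-isotrivial family with constant Prym variety.

\section{Preliminaries}
In this section we fix the notation for families of curves and of coverings,
and we state the known results that enter the proofs.

\subsection{Families of stable curves}\label{stable}
Let $B$ be a smooth projective curve and let $p\colon\X\to B$, with sections
$\si_1,\dots,\si_n$ ($n\ge 0$), be a family of stable $n$-pointed curves of
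genus $g\ge 2$ with smooth general fiber. Near a node $x$ of a fiber, $\X$ has
an equation $uv=t^{\de_x}$, where $t$ is a local parameter on $B$. We call
$\de_x$ the {\em thickness} of $x$, and we set
$$\la:=\deg p_*\omega_{\X/B},\qquad \psi_i:=K_{\X/B}\cdot\si_i=-\si_i^2 .$$
For any family of nodal curves with smooth general fiber, Noether's formula
reads
\begin{equation}\label{noether}
12\la=K_{\X/B}^2+\sum_x\de_x .
\end{equation}

We say that $x$ is a {\em tail node} if it divides its fiber into two parts, one
of which has arithmetic genus $0$. In this case $S_x$ is the set of indices $i$
such that $\si_i$ meets that part.

Let $\bar\X\to B$ be the family of stable curves obtained by forgetting the
sections, and let $\bar\si_i$ be the image of $\si_i$. The degree of its Hodge
bundle is again $\la$. We denote by $\de$ the sum of the thicknesses of its
nodes, and we set
$$\kappa:=K_{\bar\X/B}^2=12\la-\de,\qquad
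\omega_i:=K_{\bar\X/B}\cdot\bar\si_i .$$
The pull-back formulas for the forgetful maps (cf. \cite[Ch. XVII, \S 4]{ACG})
give
\begin{equation}\label{forget}
\de=\sum_{x\ \mathrm{not\ tail}}\de_x,\qquad
\psi_i=\omega_i+\sum_{x\ \mathrm{tail},\ i\in S_x}\de_x .
\end{equation}
One has $\la\ge 0$, with equality iff $\bar\X$ becomes a product after a finite
base change.

\begin{thm}\label{slope}
Assume that $\la>0$. Then:
\begin{itemize}
\item[a)] $\de\le (8+4/g)\la$, or equivalently $(g-1)\de\le (2g+1)\kappa$. In
particular $\kappa>0$. If equality holds, the general fiber is hyperelliptic;

\item[b)] $\omega_i\ge \kappa/(4g(g-1))$ for every $i$;

\item[c)] if the relative irregularity $q'$ of the family is positive, then
$\de\le 8\la$, and equality implies $q'=1$;

\item[d)] if $g\ge 6$ and some smooth fiber satisfies the Gieseker--Petri
condition, then $\de<8\la$.
\end{itemize}
\end{thm}
\begin{proof}
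For a) see Proposition 4.3 and Theorem 4.12 of \cite{CH}. The inequality is also
proved in \cite{Xi}, and so is statement c).

Statement b) goes back to Arakelov. The minimal resolution of $\bar\X$ is
crepant. If $K$ is its relative canonical class and $\si$ is the lift of
$\bar\si_i$, then $K\cdot\si=-\si^2=\omega_i$. Since $K-(2g-2)\si$ has degree
$0$ on the fibers, the Hodge index theorem gives
$$0\ge (K-(2g-2)\si)^2=\kappa-4g(g-1)\omega_i .$$

For d) we use an effective divisor on $\overline\M_g$ whose smooth members
violate the Gieseker--Petri condition, and whose class is a positive multiple of
$a\la-\sum b_j\de_j$, with $b_j\ge b_0>0$ for all $j$. For $g$ odd the
Brill--Noether divisor has these properties, with $a/b_0=6+12/(g+1)$
(\cite{HM}, \cite[Theorem 1]{EH}). For $g=2k-2$ the Petri divisor has them,
with $a=6k^2+k-6$ and $b_0=k(k-1)$ (\cite[Theorem 2]{EH}). In both cases
$a/b_0<8$ for $g\ge 6$. The image of $B$ lies neither in this divisor nor in
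the boundary, hence $a\la\ge b_0\de$.
\end{proof}

\subsection{Admissible coverings and isogeny factors}\label{admissible}
Consider a family of $G$-coverings $Z_t\to X_t$ of curves of genus $g\ge 2$.
After shrinking $T$ and making a finite base change, it extends to a family of
admissible $G$-coverings
$$\Z\longrightarrow\X\longrightarrow B$$
over a smooth projective curve (cf. \cite{ACV}, \cite{BR}). This means that
$(\X;\si_1,\dots,\si_n)$ is as in \S\ref{stable}, that $z\colon\Z\to B$ is a
family of connected nodal curves with $\Z/G=\X$, and that:
\begin{itemize}
\item[i)] $\Z\to\X$ is branched along the $\si_i$, and is \'etale outside the
$\si_i$ and the nodes;
\item[ii)] the points over the nodes of $\X$ are the nodes of $\Z$, and the
stabilizer of a node $uv=t^m$ is cyclic and acts by
$(u,v)\mapsto(\zeta u,\zeta^{-1}v)$.
\end{itemize}
After a further base change, we may assume that the reduced preimage of each
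$\si_i$ is a disjoint union of sections.

We denote by $\ga_i\in G$ the monodromy around $\si_i$ in a smooth fiber, and
by $\ga_x\in G$ the monodromy along the vanishing cycle of a node $x$. These
elements are defined up to conjugation and inversion, and they generate the
stabilizers of points lying over $\si_i$ and $x$. The vanishing cycle of a tail
node $x$ bounds a disc that contains exactly the branch points indexed by
$S_x$. Therefore, for suitable orientations,
\begin{equation}\label{product}
\ga_x \text{ is a product of conjugates of the } \ga_i,\ i\in S_x,
\text{ each taken once.}
\end{equation}

Let $V$ be a finite dimensional representation of $G$ over $\QQ$, and let
$\Lambda\subset V$ be an invariant lattice. We define $P_V$ as the identity
component of $(\Lambda\ot J(Z_t))^G$. Up to isogeny it is independent of
$\Lambda$ and additive in $V$, and for $V=\QQ[G/H]$ it is the Jacobian of
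$Z_t/H$. The family of the $P_V$ extends to a semiabelian scheme over $B$.
Since $V$ is self-dual, the Hodge bundle of this extension is
$(V\ot z_*\omega_{\Z/B})^G$. We set
$$\la_V:=\deg\,(V\ot z_*\omega_{\Z/B})^G .$$
If $P_V$ is constant, then the semiabelian scheme becomes a product after a
finite base change, and so $\la_V=0$.

\subsection{The weight of a unitary matrix}\label{weight}
Let $A$ be a unitary matrix with eigenvalues $\exp(2\pi\sqrt{-1}\mu_j)$, where
$0\le\mu_j<1$. We define its {\em weight} by
$$w(A):=\frac12\sum_j\mu_j(1-\mu_j).$$
The weight is invariant under conjugation and inversion, and it is positive
unless $A=1$.

\begin{lem}\label{subadditive}
If $A$ and $A'$ are unitary matrices of the same size, then
$w(AA')\le w(A)+w(A')$.
\end{lem}
\begin{proof}
Denote by $s_j(M)$ the singular values of a square matrix $M$. Rotfel'd's
inequality (\cite[Theorem IV.2.14]{Bh}) states that, if
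$\phi\colon[0,\infty)\to[0,\infty)$ is concave and $\phi(0)=0$, then
$\Phi(M):=\sum_j\phi(s_j(M))$ satisfies $\Phi(M+M')\le\Phi(M)+\Phi(M')$.

Define $\phi(2\sin\pi\mu)=\mu(1-\mu)/2$ for $0\le\mu\le 1/2$, and $\phi(s)=1/8$
for $s\ge 2$. Writing $\nu=1/2-\mu$, we have
$$\phi'(2\sin\pi\mu)=\frac{1-2\mu}{4\pi\cos\pi\mu}
=\frac{\nu}{2\pi\sin\pi\nu}.$$
This is a positive increasing function of $\nu\in(0,1/2]$, so $\phi$ is concave.
The matrix $1-A$ is normal, with singular values $2\sin\pi\mu_j$, hence
$\Phi(1-A)=w(A)$. To conclude, write $1-AA'=(1-A)+A(1-A')$ and observe that
$A(1-A')$ and $1-A'$ have the same singular values.
\end{proof}

For a rational representation $V$ of $G$ and $\ga\in G$, we write $w_V(\ga)$ for
the weight of $\ga$ acting on $V\ot\mathbb C$, and we set
$m_V:=\max_{\ga\in G}w_V(\ga)$.

\begin{lem}\label{max}
Let $V$ be a rational representation of $G$ of dimension $r$.
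\begin{itemize}
\item[a)] If $V=\QQ[G/H]$ and $\ga$ acts on $G/H$ with cycles of lengths
$e_1,\dots,e_k$, then $12\,w_V(\ga)=\sum_j(e_j-1/e_j)$;

\item[b)] $m_V\le r/8$;

\item[c)] if $G$ has odd order, then $m_V\le r/9$.
\end{itemize}
\end{lem}
\begin{proof}
The eigenvalues of a cycle of length $e$ are the $e$-th roots of unity, and
$$\frac12\sum_{j=0}^{e-1}\frac je\Bigl(1-\frac je\Bigr)
=\frac1{12}\Bigl(e-\frac1e\Bigr).$$
This proves a). Statement b) follows from $\mu(1-\mu)\le 1/4$.

By M\"obius inversion, the primitive $e$-th roots of unity contribute together
$$\frac1{12}\Bigl(\varphi(e)-\frac1e\prod_{\ell\mid e}(1-\ell)\Bigr)
\le\frac{\varphi(e)}{12}\Bigl(1+\frac1e\Bigr),$$
where $\varphi$ is Euler's function and $\ell$ runs over primes. For $e\ge 3$
this is at most $\varphi(e)/9$, and for $e=1$ the contribution is $0$. Since $V$
is rational, the primitive $e$-th roots of unity all occur with the same
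multiplicity as eigenvalues of $\ga$. If $|G|$ is odd, then $e=2$ does not
occur, and c) follows.
\end{proof}

\section{The degree of the Hodge bundle}\label{degree}
Throughout this section $\Z\to\X\to B$ is as in \S\ref{admissible}, and $V$ is a
rational representation of $G$ of dimension $r$. The next formula is a form of
the Grothendieck--Riemann--Roch computations of \cite{BR} and \cite{Ch}. For
rational representations it has a short proof, which we include.

\begin{prop}\label{formula}
One has
$$\la_V=r\la+\sum_{i=1}^n w_V(\ga_i)\,\psi_i-\sum_x w_V(\ga_x)\,\de_x ,$$
where $x$ runs over all the nodes of the fibers of $\X$.
\end{prop}
\begin{proof}
Both sides are additive in $V$. By Artin's theorem (\cite[\S 13.1]{Se}), the
character of $V$ is a rational linear combination of permutation characters.
So we may assume that $V=\QQ[G/H]$. Then $\Y:=\Z/H$ is a family of nodal curves,
$\pi\colon\Y\to\X$ has degree $r$, and $\la_V$ is the degree of the Hodge bundle
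of $\Y\to B$.

We have $\pi^*\si_i=\sum_j e_{ij}\tau_{ij}$, where the $\tau_{ij}$ are disjoint
sections and the $e_{ij}$ are the lengths of the cycles of $\ga_i$ on $G/H$. The
projection formula gives $\tau_{ij}^2=-\psi_i/e_{ij}$ and
$\pi^*K_{\X/B}\cdot\tau_{ij}=\psi_i$. Since
$K_{\Y/B}=\pi^*K_{\X/B}+\sum(e_{ij}-1)\tau_{ij}$, by Lemma \ref{max}, a), we get
\begin{align*}
K_{\Y/B}^2&=rK_{\X/B}^2+\sum_{i,j}
\Bigl(2(e_{ij}-1)-\frac{(e_{ij}-1)^2}{e_{ij}}\Bigr)\psi_i\\
&=rK_{\X/B}^2+12\sum_i w_V(\ga_i)\psi_i .
\end{align*}
The nodes of $\Y$ over a node $x$ correspond to the cycles of $\ga_x$ on $G/H$.
By condition ii) of \S\ref{admissible}, a cycle of length $e$ gives a node of
thickness $\de_x/e$. The lengths add up to $r$, so these thicknesses add up to
$(r-12\,w_V(\ga_x))\de_x$. The claim now follows from \eqref{noether}, applied
to $\Y$ and to $\X$.
\end{proof}

The tail nodes enter this formula with a negative sign, and they are not
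controlled by the slope of $\bar\X$. However, they are compensated by the terms
$\psi_i$.

\begin{thm}\label{lower}
One has
$$\la_V\ge r\la-m_V\,\de+\sum_{i=1}^n w_V(\ga_i)\,\omega_i .$$
\end{thm}
\begin{proof}
By Proposition \ref{formula} and the second formula of \eqref{forget},
\begin{align*}
\la_V=r\la+\sum_i w_V(\ga_i)\omega_i
&-\sum_{x\ \mathrm{not\ tail}}w_V(\ga_x)\de_x\\
&+\sum_{x\ \mathrm{tail}}
\Bigl(\sum_{i\in S_x}w_V(\ga_i)-w_V(\ga_x)\Bigr)\de_x .
\end{align*}
Each term of the last sum is $\ge 0$, by \eqref{product} and Lemma
\ref{subadditive}. The sum over the other nodes is at most $m_V\de$, by the
first formula of \eqref{forget}.
\end{proof}

\begin{cor}\label{constant}
Assume that the family $Z_t\to X_t$ is not isotrivial, that every $\ga_i$ acts
non-trivially on $V$, and that $P_V$ is constant. Then $\la>0$ and
$$m_V\,\de\ge r\la+\frac{\kappa}{4g(g-1)}\sum_{i=1}^n w_V(\ga_i).$$
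\end{cor}
\begin{proof}
We have $\la_V=0$. Suppose that $\la=0$. After a base change
$\bar\X=X\times B$, so $\de=0$ and $\omega_i$ is $2g-2$ times the degree of the
map $B\to X$ defined by $\bar\si_i$. Since $w_V(\ga_i)>0$, Theorem \ref{lower}
shows that all these maps are constant. There are only finitely many
$G$-coverings of $X$ with given branch points, so the family is isotrivial, a
contradiction.

Hence $\la>0$, and the inequality follows from Theorem \ref{lower} and Theorem
\ref{slope}, b).
\end{proof}

\section{Coverings with constant Prym variety}\label{prym}
We now prove Theorem 1, starting with the inequality.

\begin{thm}\label{main}
Let $Y_t\to X_t$ be a non-isotrivial family of coverings of degree $d\ge 2$ of
curves of genus $g\ge 2$, with ramification divisor of degree $R$. If
$P(Y_t/X_t)$ is constant, then
$$(d+1)R\le 4g(d-1)\bigl(3-(g-1)(d-2)\bigr).$$
In particular $(g-1)(d-2)\le 3$. If $(g-1)(d-2)=3$, then the coverings are
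\'etale and the curves $X_t$ are hyperelliptic.
\end{thm}
\begin{proof}
After shrinking the base and making a finite base change, the Galois closures
$Z_t\to X_t$ form a family of $G$-coverings, with $Y_t=Z_t/H$. It is not
isotrivial, and $G$ acts faithfully on the $d$ elements of $G/H$. We use the
notation of \S\ref{admissible} for this family. Write
$\QQ[G/H]=\QQ\oplus V$. Then $V$ is a faithful representation of dimension
$d-1$, and $P_V$ is isogenous to $P(Y_t/X_t)$. So Corollary \ref{constant}
applies, and in particular $\la>0$ and $\kappa>0$.
\medskip

\noindent{\bf Step 1.} {\em $12\,m_V\le d-1/d$ and
$12\sum_i w_V(\ga_i)\ge (1+1/d)R$.}
\smallskip

The weights on $V$ and on $\QQ[G/H]$ coincide. If $\ga$ has cycles of lengths
$e_1,\dots,e_k$, then by Lemma \ref{max}, a),
$$12\,w_V(\ga)=d-\sum_j\frac1{e_j}=\sum_j(e_j-1)\Bigl(1+\frac1{e_j}\Bigr).$$
Since $e_j\le d$, the first expression is at most $d-1/d$, and the second is at
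least $(1+1/d)\sum_j(e_j-1)$. Summing the latter bound over
$\ga_1,\dots,\ga_n$ gives $(1+1/d)R$.
\medskip

\noindent{\bf Step 2.} {\em One has}
\begin{equation}\label{key}
\de\ge\Bigl(d+\frac{(d+1)R}{4g(g-1)(d-1)}\Bigr)\kappa .
\end{equation}

Multiply the inequality of Corollary \ref{constant} by $12$. By Step 1 and the
relation $12\la=\kappa+\de$, we obtain
$$\Bigl(d-\frac1d\Bigr)\de\ge (d-1)(\kappa+\de)
+\frac{(d+1)R}{4dg(g-1)}\,\kappa .$$
Subtracting $(d-1)\de$ and multiplying by $d/(d-1)$ gives \eqref{key}.
\medskip

\noindent{\bf Step 3.} {\em End of the proof.}
\smallskip

By Theorem \ref{slope}, a), we have $(g-1)\de\le(2g+1)\kappa$. Since
$\kappa>0$, \eqref{key} gives
$$\frac{(d+1)R}{4g(d-1)}\le 2g+1-d(g-1)=3-(g-1)(d-2).$$
If the right hand side is $0$, then $R=0$ and $(g-1)\de=(2g+1)\kappa$, so the
curves $X_t$ are hyperelliptic by Theorem \ref{slope}, a).
\end{proof}

The other half of Theorem 1 is provided by known examples (cf. \cite{AP},
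\cite{LO}), which we recall.

\begin{prop}\label{examples}
If $g\ge 2$, $d\ge 2$ and $(g-1)(d-2)\le 3$, then there is a non-isotrivial
family of \'etale cyclic coverings of degree $d$ of curves of genus $g$ with
constant Prym variety.
\end{prop}
\begin{proof}
Let $d=2$. Fix a polynomial $F$ of degree $2g$ with simple roots, and let $X$ be
the curve $y^2=(x-a)(x-b)F(x)$. The square root of $F$ defines an \'etale double
covering of $X$, whose Prym variety is isogenous to the Jacobian of $y^2=F(x)$.
It is enough to let $a$ vary.

For $d\ge 3$ the possible pairs $(g,d)$ are $(2,3)$, $(2,4)$, $(2,5)$, $(3,3)$
and $(4,3)$. For an \'etale cyclic covering, the first cohomology of the Prym
variety is the sum of $d-1$ eigenspaces, each with $h^{1,0}=h^{0,1}=g-1$. The
periods of a pair of conjugate eigenspaces vary in a domain of dimension
$(g-1)^2$. Those of the real eigenspace, which occurs for $d$ even, vary in a
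domain of dimension $g(g-1)/2$. So in the first four cases the image of the Prym
map has dimension at most $1$, $2$, $2$ and $4$ respectively, which is less than
$3g-3$.

Finally let $(g,d)=(4,3)$ and take $X$ hyperelliptic. The hyperelliptic
involution acts as $-1$ on $J(X)$, so $Y\to\PP^1$ is Galois with group $S_3$.
The quotient $D$ of $Y$ by a transposition is a triple covering of $\PP^1$ with
$10$ simple branch points, hence it has genus $3$, and $P(Y/X)$ is isogenous to
$J(D)^2$. The curve $X$ has $7$ moduli, while $D$ has at most $6$.
\end{proof}

\begin{rem}\label{list}
{\em The number $R$ is even, and $g(Y)=d(g-1)+1+R/2$. So for $d\ge 3$ Theorem
\ref{main} leaves only the following cases:
$$
\begin{array}{c|ccccc}
(g,d)&(2,3)&(2,4)&(2,5)&(3,3)&(4,3)\\ \hline
R&\le 8&\le 4&0&\le 6&0\\
g(Y)&\le 8&\le 7&6&\le 10&10
\end{array}
$$
We do not claim that the bounds on $R$ in the first, second and fourth columns
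are sharp.}
\end{rem}

\section{The relative irregularity}
Here we deduce Corollary 2. Recall that the relative irregularity of a fibration
is the dimension of the fixed part of the Jacobians of its fibers. In
particular it does not decrease under base change.

\begin{proof}[Proof of Corollary 2]
We keep the notation of the proof of Theorem \ref{main}, and we denote by $q'$
the relative irregularity of $\bar\X\to B$. Since $J(Y_t)$ is isogenous to
$J(X_t)\times P(Y_t/X_t)$, we have
$$q_f\le h-g+q',\qquad h=d(g-1)+1+R/2 .$$

Assume first that $q'>0$. By Theorem \ref{slope}, c), we have $\de\le 8\la$,
that is $\de\le 2\kappa$. Then \eqref{key} forces $d=2$, $R=0$ and $\de=8\la$,
hence $q'=1$. So $h=2g-1$ and $q_f\le g=(h+1)/2$.

Assume now that $q'=0$. Then
$$2q_f-h\le h-2g=(g-1)(d-2)-1+R/2 .$$
If $d=2$, then $R\le 4$ by the theorem of \cite{NO} stated in the Introduction,
so again $q_f\le (h+1)/2$. If $d\ge 3$, then $h\le 10$ by Remark \ref{list}, and
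$q_f\le h/2+1$ provided that $(g-1)(d-2)+R/2\le 3$. By the same Remark, this
condition can fail only if $(g,d,R)$ is one of $(2,3,6)$, $(2,3,8)$, $(2,4,4)$,
$(3,3,4)$, $(3,3,6)$. These are the five types in the statement.
\end{proof}

None of the five types is \'etale. For \'etale coverings the bound
$q_f\le h/2+1$ therefore always holds, and it is attained in genus $6$ and $10$
by the fibrations of \cite{AP}.

\section{Isogeny factors of Galois coverings}
For an arbitrary representation we only know that $m_V\le r/8$. This is still
enough, provided that the family of base curves has slope less than $8$.

\begin{proof}[Proof of Theorem 3]
Suppose that the family is not isotrivial, and set $r=\dim V$. By Corollary
\ref{constant} we have $\la>0$ and $m_V\de\ge r\la$.

In case a), Lemma \ref{max}, b), gives $\de\ge 8\la$. The Gieseker--Petri
condition is open, so it holds for the general $X_t$, and we contradict Theorem
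\ref{slope}, d).

In case b), Lemma \ref{max}, c), gives $\de\ge 9\la$. Since $8+4/g<9$ for
$g\ge 5$, this contradicts Theorem \ref{slope}, a).
\end{proof}

The bound $g\ge 6$ in a) is sharp, as noted in the Introduction. The bound
$g\ge 5$ in b) is sharp by the case $(g,d)=(4,3)$ of Proposition \ref{examples}.

\end{document}
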